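\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\s}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\pp}[1]{\mathbb P^{#1}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ms}{\mathsf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\reg}{reg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Generators of the ideals of secant varieties]{On the doubly exponential degrees of generators of the ideals of secant varieties of Segre varieties}
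\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the largest degree of a minimal generator of the ideal of $\s_r(\pp{r-1}\times\pp{r-1}\times\pp{r-1})$ is $2^{2^{r^{2-o(1)}}}$, although equations of degree $2^{O(r^2)}$ cut out the variety as a set. The lower bound already holds locally, at a concise tensor of minimal border rank. We obtain the same growth for the principal component of the variety of commuting matrices, and doubly exponential growth for $\s_r(\pp{10}\times\pp{r-1}\times\pp{r-1})$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $K$ of any characteristic, and put
$$
\s_r(a,b,c)=\overline{\Big\{\sum_{i=1}^r a_i\ot b_i\ot c_i\Big\}}\subset K^a\ot K^b\ot K^c .
$$
This is the cone over the $r$-th secant variety of the Segre variety $\pp{a-1}\times\pp{b-1}\times\pp{c-1}$. Its points are the tensors of {\it border rank} at most $r$. In complexity theory its equations certify lower bounds for bilinear maps. In statistics they are the invariants of a model with one hidden variable.

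The program of finding generators for the ideals of these varieties began with very good answers. In characteristic zero, Landsberg and Manivel \cite{LM} showed that cubics generate the ideal of $\s_2(a,b,c)$. Landsberg and Weyman \cite{LW} found generators for $\s_r(2,b,c)$, for $\s_3(a,b,c)$, and for $\s_2$ with four factors. They also reduced all three factor formats to the basic cases $\s_r(r,r,r)$. Raicu \cite{Ra} then settled $\s_2$ for any number of factors. All of these ideals are generated in degree $r+1$.

Progress has been slower for larger $r$. Set-theoretic equations for $\s_4(4,4,4)$ are given in \cite{Fr,BO,FG}, and its normalization is studied in \cite{JJ}. Draisma and Kuttler \cite{DK} bound the degree of set-theoretic equations by a function of $r$ alone, for any number of factors. Numerical computations of Hauenstein, Ikenmeyer and Landsberg \cite{HIL} indicate that large degrees occur: they find no equation of degree below $19$ for $\s_6(4,4,4)$, and degree at least $187{,}000$ for the hypersurface $\s_{18}(7,7,7)$. We know of no published lower bound for the degrees of the generators that is superpolynomial in $r$.

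Here we determine how these degrees grow. They are nearly as large as general regularity bounds permit for a variety of the same dimension and degree. Our lower bounds are local, in the following sense.

\begin{definition}
Let $\cV$ be a reduced closed subscheme of a vector space $V$, and let $T\in\cV$. Write $d(\cV,T)$ for the least $D$ such that the elements of $I(\cV)$ of degree at most $D$ generate $I(\cV)\mathcal O_{V,T}$. If $\cV$ is a cone, write $d(\cV)$ for the largest degree of a minimal generator of $I(\cV)$. Then $d(\cV)\ge d(\cV,T)$ for every $T$.
\end{definition}

\subsection*{Notation}
Logarithms are to base $2$, and implied constants are absolute. A tensor is {\it concise} if it does not lie in a smaller tensor product of subspaces of the factors. We write $\cC_r$ for the closure of the set of simultaneously diagonalizable $(r-1)$-tuples of $r\times r$ matrices. This is the principal component of the variety of commuting tuples.

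\smallskip

We prove three theorems.

\begin{theorem}\label{main}
There is a constant $\kappa_1>0$ such that for all large $r$,
$$
r^2\,2^{-\kappa_1\sqrt{\log r}}\ \le\ \log\log d(\s_r(r,r,r))\ \le\ 3r^2 .
$$
The lower bound also holds for $d(\s_r(r,r,r),T)$, where $T$ is a suitable concise tensor of border rank $r$.
\end{theorem}

The next theorem should be compared with $d(\s_r(2,b,c))\le r+1$ from \cite{LW}.

\begin{theorem}\label{eleven}
There is a constant $\kappa_2>0$ such that for all large $r$ there is a tensor $T$ of rank $r$ with
$$
\log\log d(\s_r(11,r,r),T)\ge \kappa_2 r .
$$
\end{theorem}

\begin{theorem}\label{commuting}
The two bounds of Theorem \ref{main} also hold for $\log\log d(\cC_r)$.
\end{theorem}

By Lemma \ref{retract}, the lower bounds for $\s_r$ persist when the factors are enlarged or further factors are added.

\begin{corollary}\label{cor}
The projective variety $\s_r(\pp{r-1}\times\pp{r-1}\times\pp{r-1})$ is cut out as a set by equations of degree at most $3^{3r^2}$. Any equations that cut it out as a scheme include one of degree at least $2^{2^{r^{2-o(1)}}}$. No polynomial in the degree bounds the Castelnuovo--Mumford regularity of these varieties.
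\end{corollary}

In particular these varieties violate the Eisenbud--Goto conjecture \cite{EG} for large $r$. The first counterexamples to that conjecture are due to McCullough and Peeva \cite{MP}. They built prime ideals whose generators record the syzygies of a given ideal, and applied this to the ideals of Mayr and Meyer \cite{MM}, whose syzygies have doubly exponential degree by Bayer and Stillman \cite{BS}. We follow their plan, but our prime ideal is prescribed, so the syzygies have to be found inside it. To encode equations by points we use constructions of von Staudt type, as in the universality theorems of Mn\"ev \cite{Mn} and Vakil \cite{Va}.

\subsection*{Overview}
The basic observation concerns the union of two graphs $y=0$ and $y=f(\xi)$: each syzygy $\sum g_if_i=0$ gives an equation $\sum g_iy_i=0$ of the union. Near a tensor with several decompositions, $\s_r$ has several branches. We arrange for them to meet like such graphs.

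In \S\ref{review} we collect the results we quote. In \S\ref{systems} we encode polynomials by configurations of points and state the main technical result, Proposition \ref{transfer}. In \S\ref{tensor} we turn a configuration into a tensor whose space of slices meets the Segre variety in a known reduced finite set. This controls every branch of $\s_r$ through the tensor, including any that arise from limits of decompositions. In \S\ref{inherit} we construct a formal equation of $\s_r$ from a syzygy and show that it does not follow from equations of low degree.

The theorems are deduced in \S\ref{case11} and \S\ref{caser}. To reach the exponent $r^{2-o(1)}$ we perform many scalar multiplications within one matrix product. No computer calculation is used.

\section{Background on regularity, retractions and the Mayr--Meyer ideals}\label{review}

\subsection{Degree and regularity}
We use the following weakened form of a bound of Hoa.

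\begin{theorem}[\cite{Hoa}]\label{hoa}
Let $I$ be a homogeneous prime ideal whose quotient ring has dimension $n\ge2$ and degree $e\ge 2$. Then $\reg I\le e^{2^n}$. In particular $I$ is generated in degrees at most $e^{2^n}$.
\end{theorem}

The cone $\s_r(r,r,r)$ has dimension $n\le 3r^2-2r$ and is parametrized by cubics. By B\'ezout's theorem its degree is at most $3^n$. The cone $\cC_r$ has dimension at most $2r^2$. It is parametrized by the tuples $(gD_i\,\mathrm{adj}\,g)_i$ with $D_i$ diagonal, so its degree is at most $(r+1)^{2r^2}$. Theorem \ref{hoa} now gives the upper bounds in Theorems \ref{main} and \ref{commuting}.

A projective variety of degree $e$ is cut out as a set by forms of degree at most $e$ \cite{Mu}. Hence Corollary \ref{cor} follows from Theorem \ref{main}. It remains to prove the lower bounds.

\subsection{Retractions}

\begin{lemma}\label{retract}
Let $T\in\cV'\subset V'$ and $\cV\subset V$. Let $\iota:V'\to V$ be an affine linear map with $\iota(\cV')\subset\cV$. Suppose a morphism $\pi$ from a neighborhood of $\iota(T)$ to $V'$ sends the points of $\cV$ into $\cV'$ and satisfies $\pi\iota=\mathrm{id}$. Then $d(\cV',T)\le d(\cV,\iota(T))$.
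\end{lemma}

\begin{proof}
For $G\in I(\cV')$, express $\pi^*G$ near $\iota(T)$ in terms of equations of $\cV$ of degree at most $d(\cV,\iota(T))$. Then apply $\iota^*$, which does not raise degrees.
\end{proof}

The lemma applies in particular to the inclusion of one tensor format in a larger one, with $\pi$ a coordinate projection.

\subsection{The Mayr--Meyer ideals}
Let $\xi$ be a finite list of variables, one of which is called $u$. For a polynomial or power series $g$ in $\xi$, let $\bar g$ be the result of setting all variables except $u$ to zero.

\begin{definition}\label{order}
A list $f=(f_0,\dots,f_s)$ in $K[\xi]$ has {\it order} $e\ge1$ if
\begin{enumerate}
\item $\bar f_i=0$ for all $i$;
\item every syzygy $\sum g_if_i=0$ has $\bar g_0\in(u^e)$;
\item some syzygy has $\bar g_0=u^e$ and $g_i(0)=0$ for all $i$.
\end{enumerate}
\end{definition}

Since $K[[\xi]]$ is flat over $K[\xi]$, condition (2) then holds for syzygies in $K[[\xi]]$ as well.

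Fix $n\ge1$. At each level $0,\dots,n$ take ten variables $\ms S,\ms F,\ms C_i,\ms B_i$, where $1\le i\le4$. At each positive level take four more variables $\ms Q_i$. Level $0$ carries the four binomials $\ms S\ms C_i-\ms F\ms C_i\ms B_i^2$. Each positive level carries the following ten binomials, in which lower case letters denote variables of the preceding level:
\begin{gather*}
\ms S-\ms Q_1\ms s\ms c_1,\qquad
\ms Q_1\ms f\ms c_1\ms b_1-\ms Q_2\ms s\ms c_2,\qquad
\ms Q_2\ms f\ms c_2-\ms Q_3\ms f\ms c_3,\\
\ms Q_3\ms s\ms c_3\ms b_1-\ms Q_2\ms s\ms c_2\ms b_4,\qquad
\ms Q_3\ms s\ms c_3-\ms Q_4\ms f\ms c_4\ms b_4,\qquad
\ms Q_4\ms s\ms c_4-\ms F,\\
\ms Q_2\ms C_i\ms f\ms b_2-\ms Q_2\ms C_i\ms B_i\ms f\ms b_3\qquad(1\le i\le 4).
\end{gather*}
Call two monomials equivalent if their difference lies in the ideal generated by all these binomials.

\begin{theorem}[{\cite[Lemmas 6 and 8]{MM}}]\label{mm}
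Let $e=2^{2^n}$, and let $\ms S,\ms F,\ms C_1,\ms B_1$ be the variables of level $n$. The monomials that are equivalent to $\ms S\ms C_1$ and divisible by $\ms S$ or $\ms F$ are exactly $\ms S\ms C_1$ and $\ms F\ms C_1\ms B_1^e$.
\end{theorem}

Keep this notation, put $u=\ms B_1$, and adjoin a variable $w$. Let $f^{(n)}$ be the list consisting of $f_0=w\ms F\ms C_1$, $f_1=\ms S\ms C_1$, and all the binomials.

\begin{lemma}\label{mmorder}
The list $f^{(n)}$ has order $e=2^{2^n}$.
\end{lemma}

\begin{proof}
Condition (1) is clear. The polynomial $u^ef_0-wf_1$ is $w$ times an element of the binomial ideal, which gives (3).

For (2), fix $j<e$. Let $\chi$ be the linear functional that sums the coefficients of the monomials equivalent to $u^jf_0$. It vanishes on the binomial ideal. Suppose a monomial in this class is divisible by $\ms S$ or $\ms F$. Multiplying it by $u^{e-j}/w$ and applying Theorem \ref{mm} shows that it equals $u^jf_0$. So $\chi(\sum g_if_i)$ is the coefficient of $u^j$ in $g_0$, and this vanishes for a syzygy.
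\end{proof}

\section{Matrix systems and their configurations}\label{systems}

\begin{definition}
A {\it matrix system} of {\it width} $m$ for a list $f$ consists of the following finite data:
\begin{itemize}
\item {\it registers} $x$, each with a value $x(\xi)\in K[\xi]^m$, including registers $0,\be_1,\dots,\be_m$ whose values are zero and the standard basis;
\item {\it matrices} $M$, each an $m$-tuple of registers $M_1,\dots,M_m$, regarded as columns;
\item {\it equations} $y=Mx$, where $x,y$ are registers and $M$ is a matrix.
\end{itemize}
A {\it solution} over a $K$-algebra $R$ assigns vectors in $R^m$ to the registers so that $0,\be_1,\dots,\be_m$ have their standard values and the equations hold. We require:
\begin{enumerate}
\item for each equation, the entries of $y(\xi)-M(\xi)x(\xi)$ are $K$-linear combinations of the $f_i$;
\item each variable in $\xi$ is a designated entry of the value of some register, and in every solution the designated entries form a common zero of the $f_i$.
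\end{enumerate}
The {\it size} of the system is $\#\text{registers}+\#\text{equations}+m\cdot\#\text{matrices}$. Its {\it degree} is the largest degree of an entry of a value.
\end{definition}

\begin{proposition}\label{transfer}
There is an absolute constant $\kappa$ with the following property. Suppose $f$ has order $e$ and has a matrix system of width $m$, size $\ell$ and degree $\delta$. Let $r\ge\kappa\ell$. Then
\begin{enumerate}
\item $d(\s_r(r,2m+9,r),T_0)\ge e/(2\delta)$ for some tensor $T_0$ of rank $r$;
\item $d(\cC_r,X)\ge e/(2\delta)$ for some tuple $X$ of linearly independent, strictly triangular matrices.
\end{enumerate}
\end{proposition}

The proof ends in \S\ref{inherit}. Until then, fix $f$ and its matrix system.

Let $\Pi=K^{m+1}\oplus K^{m+1}$, with elements written $(v',z',v'',z'')$, where $v',v''\in K^m$. We define a set of labels $p$, called {\it points}, with positions $\pi_p(\xi)\in\Pi\ot K[\xi]$. Different points may have the same position. Each register $x$ gives two points
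$$
x'=(x(\xi),1,0,0),\qquad x''=(0,0,x(\xi),1).
$$
We also take a point $[x,y]=(x(\xi),1,y(\xi),1)$ for each of the following pairs: $(x,x)$ for every register, $(\be_i,0)$ and $(0,\be_i)$ for every $i$, $(\be_i,M_i)$ for every matrix and every $i$, and $(x,y)$ for every equation $y=Mx$.

A {\it flat} $L$ is one of the following subspaces $L(\xi)\subset\Pi$, together with a list $Q_L$ of points:
\begin{itemize}
\item the first summand, with all the $x'$;
\item the second summand, with all the $x''$;
\item the hyperplane $z'=z''$, with all the $[x,y]$;
\item the diagonal, with all the $[x,x]$;
\item for each point $[x,y]$, the span of $x'$ and $y''$, with $x',y'',[x,y]$;
\item for each matrix $M$, the graph $\{(v,z,M(\xi)v,z)\}$, with $[0,0]$, the $[\be_i,M_i]$, and the $[x,y]$ for which $y=Mx$ is an equation.
\end{itemize}
Let $n_L=\dim L(0)$. The number of points and the sum $\sum_Ln_L$ are both $O(\ell)$. Each $L(\xi)$ is the image of a linear map $\psi_L(\xi):K^{n_L}\to\Pi$ depending polynomially on $\xi$. By requirement (1) on a matrix system,
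\begin{equation}\label{defect}
\pi_p(\xi)=\psi_L(\xi)g_{Lp}(\xi)+\omega_{Lp}(f(\xi))\qquad(p\in Q_L),
\end{equation}
where $\psi_L$ and $g_{Lp}$ have degree at most $\delta$ and $\omega_{Lp}:K^{s+1}\to\Pi$ is a constant linear map.

\begin{lemma}\label{staudt}
Let $R$ be a local $K$-algebra with residue field $K$, and let $\tilde\pi_p\in\Pi\ot R$ lift the vectors $\pi_p(0)$. One can attach to these data a tuple $\tilde\xi$ in $R$, with one entry for each variable, so that:
\begin{enumerate}
\item $\tilde\xi$ is compatible with local homomorphisms and unchanged by rescaling the $\tilde\pi_p$;
\item $\tilde\xi=\xi$ when $R=K[[\xi]]$ and $\tilde\pi_p=\pi_p(\xi)$;
\item if for each flat $L$ the $\tilde\pi_p$ with $p\in Q_L$ lie in a submodule with $n_L$ generators, then $f(\tilde\xi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Denote each lifted vector by its label. Choose a covector $\zeta$ that lifts $z'-z''$ and annihilates $[0,0]$, the $[\be_i,0]$ and the $[0,\be_i]$. It is unique up to a unit. Rescale so that $\zeta(x')=1$ and $\zeta(x'')=-1$ for all $x$. Choose coordinates in which the basis $0',\be_i',0'',\be_i''$ has its standard position. Then $\zeta=z'-z''$. Let $\tilde x\in R^m$ consist of the first $m$ coordinates of $x'$, and let $\tilde\xi$ consist of the designated entries. Statements (1) and (2) are immediate.

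Assume the hypothesis of (3). By Nakayama's lemma, any $n_L$ points of $Q_L$ that are independent over the residue field generate the submodule in question. The first two flats therefore give $x'=(\tilde x,1,0,0)$ and $x''=(0,0,x^\dagger,1)$ for some $x^\dagger$. The hyperplane and the span of $x',y''$ show that $[x,y]$ is a unit multiple of $x'+y''$. The diagonal is spanned by $[0,0]$ and the $[\be_i,\be_i]$, so $x^\dagger=\tilde x$. The graph of $M$ is spanned by $[0,0]$ and the $[\be_i,M_i]$, so $\tilde y=\tilde M\tilde x$ for each equation. Thus the $\tilde x$ form a solution, and $f(\tilde\xi)=0$.
\end{proof}

\section{A tensor with finitely many decompositions}\label{tensor}

\subsection{The construction}
Let $B=H\oplus\Pi\oplus N$, where $H=\langle h_0,h_1,h_2\rangle$ and $\dim N=4$. Thus $\dim B=2m+9$. We enlarge the set of points to a set $P$ and give each $p\in P$ a vector $b_p(\xi)$ in $B$.

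For a point of \S\ref{systems} put $b_p=\pi_p(\xi)+\theta_ph_1$, with $\theta_p\in K$ general. We may add any number of {\it padding} points, which are copies of $0'$ with new scalars $\theta_p$ and belong to no list. We also add a set $O=\{o_0,o_1,o_2\}$ with vectors $h_0$, $h_0+h_1$, $h_0+h_2$. All these points are called {\it public}.

To each flat we attach two {\it blocks}, and we number the blocks $1,\dots,k$. Choose two-dimensional subspaces $N_1,\dots,N_k\subset N$, any two of which meet in zero. If block $j$ belongs to $L$, put $n_j=n_L+4$ and
$$
U_j=\langle h_1,h_2\rangle\oplus L(0)\oplus N_j,\qquad B_j=Kh_0\oplus U_j .
$$
Let $\psi_j(\xi):K^{n_j}\to B$ be the direct sum of $\psi_L(\xi)$ and a constant isomorphism onto $\langle h_1,h_2\rangle\oplus N_j$. The block has a set $P_j$ of $4n_j+1$ new {\it private} points, with $b_p=\psi_j(\xi)g_p$ for general constant vectors $g_p\in K^{n_j}$. Put $S_j=O\cup Q_L\cup P_j$.

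For part (2) of Proposition \ref{transfer} only, we add a block numbered $0$. It has $U_0=B$, $n_0=\dim B$, a set $P_0$ of $4n_0+1$ private points with general constant vectors $b_p\in B$, and $S_0=P_0$. Everything up to \S\ref{conclusion} holds with or without this block.

In every block choose a subset $D_j\subset P_j$ of size $n_j$ and two distinct points $z_j,z_j'\in D_j$. The general choices give the following properties at $\xi=0$.
\begin{itemize}
\item[(G1)] No two of the $b_p$ are proportional.
\item[(G2)] The $b_p$ with $p\in D_j$ form a basis of $U_j$.
\item[(G3)] If $j\ge1$, $i\ne j$ and $p\in P_i$, then $b_p\notin B_j$.
\item[(G4)] No nonzero quadric $\gamma\phi'-\gamma'\phi$ with $\gamma,\gamma',\phi,\phi'\in U_j^*$ vanishes at $4n_j$ points of $P_j$.
\end{itemize}
For (G3), note that $U_i$ contains a two-dimensional subspace of $N$ meeting $B_j$ in zero. For (G4), the closure of the set of such quadrics is a cone of dimension at most $4n_j$, and each general point lowers the dimension until it is zero.

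Call a point {\it free} if it is different from $o_0$ and lies in no $D_j$. Let $C$ have a basis consisting of vectors $c_p$, one for each free point, and one further vector $c_*$. With a new variable $t$, put $c_{o_0}=tc_*-c_{o_1}-c_{o_2}$. Then
$$
\sum_{p\in O}b_p\ot c_p=h_1\ot c_{o_1}+h_2\ot c_{o_2}+t\,h_0\ot c_* .
$$
For a block $j$ belonging to $L$, and $\eta=(\eta_0,\dots,\eta_s)$, put
$$
\epsilon_j(t,\eta)=t\,h_0\ot c_*+\sum_{p\in Q_L}\omega_{Lp}(\eta)\ot c_p .
$$
Put $\epsilon_0=0$. Define the vectors $c_q(\xi)$ for $q\in D_j$ by
\begin{equation}\label{circuit}
\sum_{p\in S_j}b_p\ot c_p=\epsilon_j(t,f(\xi)).
\end{equation}
For $j=0$ this is possible by (G2). For $j\ge1$, subtract $\epsilon_j$ from the sum of the terms with $p\notin D_j$. By \eqref{defect}, the result is the image under $\psi_j\ot1$ of a tensor in $K^{n_j}\ot C$ of degree at most $\delta$ in $\xi$. Since the $g_q$ with $q\in D_j$ form a basis, we can cancel that tensor. In both cases $c_q$ has degree at most $\delta$ and is a combination of the $c_p$ with $p\in S_j$ free.

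Let $E$ be the vector space with generators $v_p$, $p\in P$, and one relation $\sum_{p\in S_j}v_p=0$ for each block. For $1\le j\le k$ take a list $y_j$ of $s+2$ new variables. Define a family of tensors $T(\xi,t,y)\in\Hom(E,B\ot C)$ by
\begin{align*}
T(v_{z_j})&=b_{z_j}\ot c_{z_j}-\epsilon_j(y_j)&&(1\le j\le k),\\
T(v_{z_j'})&=b_{z_j'}\ot c_{z_j'}+\epsilon_j(y_j)-\epsilon_j(t,f(\xi))&&(1\le j\le k),\\
T(v_p)&=b_p\ot c_p&&\text{for all other }p.
\end{align*}
It is well defined by \eqref{circuit}, and its entries have degree at most $2\delta$ in $\xi$. Put $T_0=T(0,0,0)$ and
$$
\cY=\{(\xi,t,y)\mid y_j=0\text{ or }y_j=(t,f(\xi)),\text{ for each }j\}.
$$
At any point of $\cY$, the $v_p$ with $T(v_p)=b_p\ot c_p$ span $E$. Hence every tensor in $T(\cY)$ has rank at most $\dim E$.

\subsection{The slices of rank one}
In this subsection $\xi=0$ and $t=0$. We record two facts about the $c_p$, for a function $\nu:P\to K$.
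\begin{itemize}
\item[(R1)] If $\sum\nu_pc_p$ has zero coordinates at the free points of $P_j$, then there is $\phi\in U_j^*$ with $\nu_p=\phi(b_p)$ for all $p\in P_j$.
\item[(R2)] If $\sum\nu_pc_p=0$ and $\nu$ vanishes at all private points, then $\nu$ is constant on $O$ and zero elsewhere.
\end{itemize}
The second is clear. For the first, write $b_p=\sum_{q\in D_j}\alpha_{pq}b_q$ for $p\in P_j\setminus D_j$. By \eqref{circuit}, the $c_p$-coordinate of $c_q$ is $-\alpha_{pq}$. So the hypothesis says $\nu_p=\sum_q\alpha_{pq}\nu_q$, as required.

\begin{lemma}\label{quadric}
Let $\Gamma\subset B^*$ be a subspace whose image in $U_j^*$ has dimension at least two. Let $P'\subset P_j$ omit at most one point, and let $\lambda:P'\to K$. Suppose that for each $\gamma\in\Gamma$ there is $\phi_\gamma\in U_j^*$ with $\lambda_p\gamma(b_p)=\phi_\gamma(b_p)$ on $P'$. Then there is $\alpha\in K$ with $(\lambda_p-\alpha)\gamma(b_p)=0$ for all $p\in P'$ and $\gamma\in\Gamma$.
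\end{lemma}

\begin{proof}
By (G4), $\gamma\phi_{\gamma'}=\gamma'\phi_\gamma$ on $U_j$ for all $\gamma,\gamma'\in\Gamma$. Choose a pair that is independent on $U_j$. Unique factorization gives $\phi_\gamma=\alpha\gamma$ for its first member. The same identity then gives $\phi_{\gamma'}=\alpha\gamma'$ for every $\gamma'$.
\end{proof}

\begin{lemma}\label{points}
The map $T_0$ is injective. The subscheme of $\mathbb PE$ defined by the $2\times2$ minors of $T_0(v)$ is reduced and consists of the $|P|$ distinct points $[v_p]$.
\end{lemma}

\begin{proof}
Take either a pair $(b,c)=(b_p,c_p)$, or a pair $(b,0)$ with $b\ne0$. In the second case, the conditions $q\ne p$ below are to be ignored. We claim that
\begin{equation}\label{claim}
T_0(v)\in b\ot C+B\ot c\quad\Longrightarrow\quad v\in\langle v_q\mid b_q\in Kb\rangle .
\end{equation}

Write $v=\sum\lambda_qv_q$. Contracting with $\gamma\in b^\perp$ gives a relation $\sum\nu^\gamma_qc_q=0$ with $\nu_q^\gamma=\lambda_q\gamma(b_q)$ for $q\ne p$. Apply (R1) and Lemma \ref{quadric} with $\Gamma=b^\perp$ to obtain a scalar $\alpha_j$ for each block. Subtract $\alpha_j$ from $\lambda$ on $S_j$, for every $j$. This does not change $v$. The new relations $\nu^\gamma$ vanish at all private points other than $p$, and hence at all private points by (R1) and (G4). By (R2), each $\nu^\gamma$ is constant on $O$ and zero elsewhere.

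If some $\nu^\gamma$ were nonzero, the vectors $\lambda_qb_q$ with $q\in O$, $q\ne p$, would be equal and nonzero in $B/Kb$. The three vectors $b_q$ with $q\in O$ would then span at most two dimensions, which is false. So $\lambda_q\gamma(b_q)=0$ for all $\gamma\in b^\perp$ and $q\ne p$. This proves \eqref{claim}.

Taking $c=0$ and $b$ proportional to no $b_q$ shows that $T_0$ is injective. Each $v_p$ is nonzero, so by (G1) the points $[v_p]$ are distinct. Taking $c=0$ and $b$ arbitrary shows that there are no other points. Finally, $b_p\ot C+B\ot c_p$ is the tangent space to the rank one matrices at $b_p\ot c_p$. So \eqref{claim} says that our scheme has zero tangent space at $[v_p]$.
\end{proof}

\section{Syzygies pass to the ideal of the secant variety}\label{inherit}

Let $\cI\subset\Hom(E,B\ot C)\times\mathbb PE$ be defined by the $2\times2$ minors of $T(v)$. Call a reduced closed subscheme $\cV\subset\Hom(E,B\ot C)$ {\it admissible} if it contains $T(\cY)$ and has a dense subset over which the fibers of $\cI$ have at least $|P|-k$ points. We will prove
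\begin{equation}\label{goal}
d(\cV,T_0)\ge e/(2\delta)\qquad\text{for every admissible }\cV .
\end{equation}

\subsection{The branches through $T_0$}
Let $\hO$ be the completed local ring of $\Hom(E,B\ot C)$ at $T_0$. The projection from $\cI$ is proper, so by Lemma \ref{points} it is finite near $T_0$. Over $\hO$ it is given by a product of finite local algebras indexed by $P$, each with closed fiber $K$. By Nakayama's lemma these algebras are quotients $\hO/\fa_p$. Thus $\fa_p$ defines the locus where the rank one slice $[v_p]$ persists.

Let $P^\circ$ be $P$ with the point $z_j$ of each block removed, and put $\fb=\sum_{p\in P^\circ}\fa_p$.

\begin{lemma}\label{branches}
If $\cV$ is admissible, then $\fb\cap(\fa_{z_1}\cdots\fa_{z_k})\subset I(\cV)\hO$.
\end{lemma}

\begin{proof}
The length of the fibers of a finite morphism is upper semicontinuous. So it is at least $|P|-k$ at every point of $\cV$ near $T_0$, closed or not. Hence a prime containing $I(\cV)\hO$ contains at least $|P|-k$ of the $\fa_p$. If it contains none of $\fa_{z_1},\dots,\fa_{z_k}$, it contains all the others, and so it contains $\fb$. Finally $I(\cV)\hO$ is radical, because the completion of a reduced local ring of a scheme of finite type over $K$ is reduced.
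\end{proof}

Put $R=\hO/\fb$. For $p\in P^\circ$, the universal tensor over $R$ sends a lift $\tilde v_p$ of $v_p$ to a product $\tilde b_p\ot\tilde c_p$. Here $\tilde b_p$ and $\tilde c_p$ lift the values of $b_p$ and $c_p$ at $\xi=0$, $t=0$, and they are unique up to units. The $\tilde v_p$ form a basis of $E\ot R$. The $\tilde c_p$ with $p$ free, together with $c_*$, form a basis of $C\ot R$, which we call the {\it moving basis}.

Scale $\tilde c_{o_0}$ so that its $c_{o_1}$-coordinate in the original basis is $-1$. Let $\tilde t\in R$ be its $c_*$-coordinate in the moving basis. Let $\tilde H$ be the span of the $\tilde b_p$ with $p\in O$. For each point $p$ of \S\ref{systems}, let $\tilde\pi_p$ be the projection of $\tilde b_p$ to $\Pi\ot R$ along $\tilde H\oplus(N\ot R)$. Lemma \ref{staudt} gives a tuple $\tilde\xi$ in $R$.

\begin{lemma}\label{persist}
We have $\tilde t\in\fa_{z_j}R$ for each $1\le j\le k$, and $f_i(\tilde\xi)\in\sum_{j=1}^k\fa_{z_j}R$ for each $i$.
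\end{lemma}

\begin{proof}
Fix $j\ge1$ and work over $R/\fa_{z_j}R$. There we also have lifts $\tilde v_{z_j},\tilde b_{z_j},\tilde c_{z_j}$. Expanding $\tilde v_{z_j}$ in the basis $\tilde v_p$ gives
\begin{equation}\label{moved}
\sum_{p\in P^\circ\cup\{z_j\}}\mu_p\,\tilde b_p\ot\tilde c_p=0,
\end{equation}
where $\mu$ reduces to the indicator function of $S_j$. The $\tilde b_q$ with $q\in D_j\cup\{o_0\}$ form a basis of a direct summand $\tilde B_j$ lifting $B_j$. For $\gamma\in\tilde B_j^\perp$ we obtain
\begin{equation}\label{contracted}
\sum_{p\notin D_j\cup\{o_0\}}\mu_p\,\gamma(\tilde b_p)\,\tilde c_p=0 .
\end{equation}

We first show that $\mu$ vanishes at the private points of all other blocks. Take the coordinates of \eqref{contracted}, in the moving basis, at the free points of the $P_i$ with $i\ne j$. Letting $\gamma$ run through a basis, we get a homogeneous linear system in the unknowns $\mu_p$ with $p\in P_i\setminus\{z_i\}$, $i\ne j$. It suffices to show that its reduction to $K$ has only the zero solution, for then its matrix has a left inverse.

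Let $\lambda$ solve the reduced system, and set $\lambda_{z_i}=0$. By (R1), Lemma \ref{quadric} applies on each $P_i$ with $\Gamma=B_j^\perp$. Its dimension hypothesis holds because $U_i$ contains a two-dimensional subspace meeting $B_j$ in zero. By (G3), $\lambda$ is constant on $P_i$. Hence $\lambda=0$.

Only free points now remain in \eqref{contracted}, so each coefficient $\mu_p\gamma(\tilde b_p)$ is zero. Since $\mu_p$ is a unit for $p\in S_j$, we conclude that
\begin{equation}\label{inside}
\tilde b_p\in\tilde B_j\qquad(p\in S_j).
\end{equation}
Next contract \eqref{moved} with a covector that is $1$ on $\tilde b_{o_0}$ and $0$ on the $\tilde b_q$ with $q\in D_j$. This expresses $\tilde c_{o_0}$ in terms of the $\tilde c_p$ with $p$ free. Hence $\tilde t=0$, which is the first assertion.

Now work modulo $\sum_{j\ge1}\fa_{z_j}R$. Let $j,j'$ be the two blocks of a flat $L$. Then $B_j\cap B_{j'}=H\oplus L(0)$. So we can select covectors from $\tilde B_j^\perp$ and $\tilde B_{j'}^\perp$ that reduce to a basis of $(H\oplus L(0))^\perp$. Their common kernel $W$ is a direct summand of rank $n_L+3$. By \eqref{inside}, $W$ contains $\tilde H$ and the $\tilde b_p$ with $p\in Q_L$. Thus these $\tilde\pi_p$ lie in the image of $W/\tilde H$, which has $n_L$ generators. Lemma \ref{staudt}(3) gives $f(\tilde\xi)=0$.
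\end{proof}

Lift $\tilde\xi$ to $\hO$. By Lemma \ref{persist} we may choose $\tau_j,a_{ij}\in\fa_{z_j}$ such that
$$
\tau_j\equiv\tilde t,\qquad\sum_{j=1}^ka_{ij}\equiv f_i(\tilde\xi)\pmod{\fb}.
$$
Let $(g_i)$ be a syzygy as in Definition \ref{order}(3), and put
$$
F=\sum_{i=0}^s\sum_{j=1}^kg_i(\tilde\xi)\,a_{ij}\prod_{j'\ne j}\tau_{j'} .
$$
Each term lies in $\fa_{z_1}\cdots\fa_{z_k}$. Modulo $\fb$ the sum is $\tilde t^{\,k-1}\sum g_i(\tilde\xi)f_i(\tilde\xi)=0$. By Lemma \ref{branches},
\begin{equation}\label{Fin}
F\in I(\cV)\hO\qquad\text{for every admissible }\cV .
\end{equation}

\subsection{A functional that detects high degree}
For $G\in K[[\xi,t,y]]$ and $J\subset\{1,\dots,k\}$, let $G_J\in K[[\xi,t,\eta]]$ be obtained by setting $y_j=(t,\eta)$ for $j\in J$ and $y_j=0$ otherwise. Put
$$
\nabla G=\sum_J(-1)^{k-|J|}G_J .
$$
This operator kills every monomial that omits one of the lists $y_j$, so $\nabla G\in(t,\eta)^k$. Let $\Lambda G\in K[[u]]$ be the coefficient of $t^{k-1}\eta_0$ in $\nabla G$, with all variables of $\xi$ except $u$ set to zero. Then $\Lambda$ kills $(t,y)^{k+1}$, and $\Lambda(gG)=\bar g\,\Lambda G$ for $g\in K[[\xi]]$.

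\begin{lemma}\label{linear}
Suppose $a\in(t,\eta)\subset K[[\xi,t,\eta]]$ vanishes under $\eta=f(\xi)$. Write its linear part in $t,\eta$ as $a_tt+\sum a_i\eta_i$, with coefficients in $K[[\xi]]$. Then $\bar a_t=0$ and $\bar a_0\in(u^e)$.
\end{lemma}

\begin{proof}
Since $\bar f=0$, the series $a$ vanishes when $\eta=0$ and $\xi$ is restricted to the $u$-axis. So $\bar a_t=0$. Write $a(\xi,0,\eta)=\sum a_i'(\xi,\eta)\eta_i$. The series $a_i'(\xi,f(\xi))$ form a syzygy of $f$, and the one with $i=0$ restricts to $\bar a_0$ on the $u$-axis. Now use Definition \ref{order}(2).
\end{proof}

\begin{lemma}\label{low}
Let $G$ be a polynomial that vanishes on $\cY$ and has degree less than $e$ in $\xi$. Then $\Lambda$ vanishes on the ideal $G\cdot K[[\xi,t,y]]$.
\end{lemma}

\begin{proof}
Each $G_J$ vanishes under $\eta=f(\xi)$. So does the coefficient of $t^{k-1}$ in $\nabla G$, and that coefficient lies in $(\eta)$. By Lemma \ref{linear}, $u^e$ divides $\Lambda G$. But $\Lambda G$ is a polynomial of degree less than $e$, so it is zero. The same argument applies to the product of $G$ with any monomial in $t,y$. The two properties of $\Lambda$ noted above finish the proof.
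\end{proof}

The family $T$ induces a homomorphism $T^*:\hO\to K[[\xi,t,y]]$.

\begin{lemma}\label{high}
$\Lambda(T^*F)\equiv u^e\pmod{u^{e+1}}$.
\end{lemma}

\begin{proof}
When $y_j=0$, the slice $T(v_{z_j})$ has rank one. Hence $T^*\fa_{z_j}\subset(y_j)$. It follows that $\nabla T^*F=\rho(F)$, where $\rho$ is $T^*$ followed by the substitution $y_j=(t,\eta)$ for all $j$. Also $\rho(\tau_j)$ and $\rho(a_{ij})$ lie in $(t,\eta)$.

Substitute further $\eta=f(\xi)$. Then $T(v_p)=b_p\ot c_p$ for all $p\in P^\circ$. So the composite homomorphism factors through $R$, and sends $\tilde b_p,\tilde c_p$ to unit multiples of $b_p,c_p$. It therefore sends $\tilde t$ to $t$. By Lemma \ref{staudt} it sends $\tilde\xi$ to $\xi$. Consequently Lemma \ref{linear} applies to $\rho(\tau_j)-t$ and to $\sum_j\rho(a_{ij})-\eta_i$.

Now restrict $\xi$ to the $u$-axis and set $\eta_1=\dots=\eta_s=0$. The linear parts in $t,\eta_0$ of $\rho(\tau_j)$ and of $\sum_j\rho(a_{ij})$ are congruent modulo $u^e$ to $t$ and to $\eta_i$, respectively. The part of degree zero of $\rho(g_i(\tilde\xi))$ is $\bar g_i$, which is divisible by $u$. So modulo $u^{e+1}$, the part of degree $k$ of $\rho(F)$ is
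$$
t^{k-1}\bar g_0\,\eta_0=u^e\,t^{k-1}\eta_0 .\qedhere
$$
\end{proof}

We can now prove \eqref{goal}. Suppose that $I(\cV)$ is generated at $T_0$ by polynomials of degree at most $D$, where $2\delta D<e$. Their pullbacks under $T$ vanish on $\cY$ and have degree less than $e$ in $\xi$. By \eqref{Fin} and Lemma \ref{low}, $\Lambda(T^*F)=0$. This contradicts Lemma \ref{high}.

\subsection{Proof of Proposition \ref{transfer}}\label{conclusion}
Before padding we have $|P|=O(\ell)$. So if $\kappa$ is large and $r\ge\kappa\ell$, we can pad until $|P|-k=r$. Note that $\dim C=|P|-\sum n_j$, where the sum runs over all blocks.

(1) Omit block $0$. Then $\dim E=r$ and $\dim C\le r$. The variety $\s_r\subset E^*\ot B\ot C$ contains $T(\cY)$. Its general element is $\sum_{i=1}^r a_i\ot b_i\ot c_i$ with the $a_i$ a basis of $E^*$, and the dual basis gives $r$ points in the fiber of $\cI$. Hence $\s_r$ is admissible. The tensor $T_0$ is injective, so its rank is exactly $r$. Apply \eqref{goal}, and enlarge $C$ using Lemma \ref{retract}.

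(2) Include block $0$. Then $\dim E=r-1$ and $\dim B+\dim C\le r$. Let $\cZ\subset E^*\ot B\ot C$ be the closure of the set of tensors
\begin{equation}\label{Z}
\sum_{i=1}^ra_i\ot b_i\ot c_i\quad\text{with}\quad\sum_{i=1}^rb_i\ot c_i=0\quad\text{and}\quad\langle c_1,\dots,c_r\rangle=C .
\end{equation}

We check that $\cZ$ is admissible. Such a tensor factors through the map $E\to K^r/K(1,\dots,1)$ given by the $a_i$. For general $a_i$ this map is an isomorphism, and the coordinate vectors give $r$ points in the fiber of $\cI$.

Next take a point of $\cY$ with $t\ne0$. Such points are dense in $\cY$. For each $j\ge1$ remove one of $z_j,z_j'$ from $P$, so that $T(v_p)=b_p\ot c_p$ at the $r$ remaining points. Then $T=\sum a_p\ot b_p\ot c_p$, summed over these points, for some $a_p\in E^*$. The $c_p$ with $p$ free or $p=o_0$ span $C$. For $p\notin P_0$ replace $(a_p,b_p)$ by $(\alpha^{-1}a_p,\alpha b_p)$, where $\alpha\ne0$. By \eqref{circuit} for $j=0$, the sum $\sum b_p\ot c_p$ is now $\alpha$ times a fixed tensor. By (G2) we can make it zero by adding $\alpha$ times a fixed vector to each $c_q$ with $q\in D_0$. The resulting tensors have the form \eqref{Z} and specialize to $T$ at $\alpha=0$. So $T(\cY)\subset\cZ$, and \eqref{goal} gives $d(\cZ,T_0)\ge e/(2\delta)$.

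It remains to compare $\cZ$ with $\cC_r\subset E^*\ot\End(K^r)$. Write $K^r=V_0\oplus C$ and $V_0=B^*\oplus V_1$. Let $\pi$ extract the block $B^*\to C$ of a tuple of matrices. Let $\iota$ insert a tensor in that block, with zeros elsewhere. A diagonalizable tuple is $\sum a_i\ot p_i$, where the $p_i$ are rank one idempotents summing to the identity. Its image under $\pi$ has the form \eqref{Z}. So $\pi(\cC_r)\subset\cZ$.

Conversely, take a tensor $T$ as in \eqref{Z}. Choose a basis $w_i$ of $K^r$ that projects to the $c_i$. The map $\beta:B^*\to K^r$, $\gamma\mapsto\sum\gamma(b_i)w_i$, has image in $V_0$. Consider the tuple that is diagonal in the basis $w_i$ with entries $a_i$, and let $X'$ be its block $V_0\to C$. Then $X'\beta=T$. Scaling, conjugating by a torus and passing to the limit shows that the tuple with sole block $X'$ lies in $\cC_r$. So does the tuple with sole block $X'g$, first for $g\in GL(V_0)$ and then for all $g\in\End(V_0)$. Taking $g=\beta$ on $B^*$ and $g=0$ on $V_1$ gives $\iota(T)\in\cC_r$.

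Lemma \ref{retract} now gives (2) with $X=\iota(T_0)$. Its members are linearly independent because $T_0$ is injective. \qed

\section{Case of $\s_r(\pp{10}\times\pp{r-1}\times\pp{r-1})$}\label{case11}

\begin{proof}[Proof of Theorem \ref{eleven}]
In width one, the equations of a matrix system are scalar multiplications. The list $f^{(n)}$ has $O(n)$ variables and $O(n)$ monomials, each of degree at most five. Take a register for each variable, and compute each monomial by successive multiplications. Impose each $f_i=0$ by an equation $y=1\cdot x$, where $x$ is the register $0$ if $f_i$ is a monomial. This is a matrix system of width $1$, size $O(n)$ and degree $5$.

For large $r$ we may therefore apply Lemma \ref{mmorder} and Proposition \ref{transfer}(1) with $n$ at least a fixed positive multiple of $r$. We get $d(\s_r(r,11,r),T_0)\ge2^{2^n}/10$. Permuting the factors gives the theorem.
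\end{proof}

\section{Case of $\s_r(\pp{r-1}\times\pp{r-1}\times\pp{r-1})$ and of commuting matrices}\label{caser}

Let $m$ be a large odd integer. By Behrend's theorem \cite{Be}, there is a set $A\subset\{1,\dots,(m-1)/2\}$ with no nontrivial three-term arithmetic progression and with $|A|\ge m\,2^{-O(\sqrt{\log m})}$. Thus for $a,a',a''\in A$,
\begin{equation}\label{ap}
a+a'\equiv2a''\pmod m\quad\Longrightarrow\quad a=a'=a''.
\end{equation}
The use of such sets to isolate independent products inside a matrix product goes back to the construction of Ruzsa and Szemer\'edi \cite{RS}.

\begin{proposition}\label{packing}
For $n=m|A|$, the list $f^{(n)}$ has a matrix system of width $m$, size $O(m\log m)$ and degree $5$.
\end{proposition}

\begin{proof}
Index the coordinates of $K^m$ by $\mathbb Z/m$. To {\it compute} $Mx$ means to add a register $y$ with value $M(\xi)x(\xi)$, together with the equation $y=Mx$. Any matrix whose columns are among $0,\be_1,\dots,\be_m$ can be added at cost $m$. We add the identity, the coordinate projection $I_A$ onto $\langle\be_a\mid a\in A\rangle$, and the matrix $J$ that sends $\be_{2a}$ to $\be_a$ for $a\in A$ and kills the other basis vectors. We also add the powers $\Sigma^{2^i}$, $2^i<m$, of the cyclic shift $\Sigma:\be_q\mapsto\be_{q+1}$. Any shift of a register can then be computed in $O(\log m)$ steps.

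An {\it array} $y$ is a family of registers $y_q$, $q\in\mathbb Z/m$, subject to the equations $y_q=I_Ay_q$. Write $y(q,a)$ for the entry of $y_q$ at $a\in A$. The equations $x=\Sigma x$ and $\be_1=I_{\{1\}}x$ force a register $x$ to have all entries equal to $1$. Repeating $I_Ax$ gives an array $\one$ with all entries $1$.

{\it Products.} Given arrays $y,z$, compute the registers $\Sigma^qy_q$. Let $M_y$ be the matrix whose $q$-th column is $\Sigma^qy_q$. Then
$$
\Sigma^{-q}M_y\Sigma^qz_q=\sum_{a,a'\in A}y(q+a,a')\,z(q,a)\,\be_{a+a'} .
$$
Compute the array $y*z$ with registers $J\Sigma^{-q}M_y\Sigma^qz_q$. By \eqref{ap},
$$
(y*z)(q,a)=y(q+a,a)\,z(q,a).
$$
Now add an array $y^\flat$ with values $y^\flat(q,a)=y(q-a,a)$, and impose $y^\flat*\one=y$. Then $y^\flat*z$ is the entrywise product of $y$ and $z$, both for the values and in every solution. So an entrywise product costs $O(m\log m)$. All the equations introduced hold exactly for the values. The new values have degree at most the sum of the degrees of $y$ and $z$.

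{\it Variables.} Write $A=\{a_1<a_2<\cdots\}$. For $0\le q<m$, assign the level $(i-1)m+q+1$ to the position $(q,a_i)$. This matches the positions with the levels $1,\dots,n$. For each of the fourteen letters $\ms X$, take an array whose value at each position is the variable $\ms X$ of the corresponding level. These are designated entries.

For each of the ten letters that occur at level zero, we also need an array $\ms X^-$ holding the variables of the preceding levels. For $1\le q<m$ use the register $\ms X^-_q=\ms X_{q-1}$. The register $\ms X_0^-$ is new. Its entry at $a_1$ is the variable of level zero, and is designated. For $i\ge2$ its entry at $a_i$ must equal $\ms X(m-1,a_{i-1})$. These conditions together say $M\ms X_0^-=M'\ms X_{m-1}$ for two matrices $M,M'$ with columns among $0,\be_1,\dots,\be_m$, so they cost $O(m)$.

{\it Equations.} For each of the ten types of binomial at positive levels, compute the arrays of its two monomials by entrywise products, and impose their equality. The discrepancies between the values are exactly the binomials of that type. This uses a bounded number of entrywise products.

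Six polynomials remain: $f_0$, $f_1$ and the four binomials of level zero. For these we store a scalar $v$ as the register $v\be_1$, and we give $w$ its own register. A constant matrix extracts any entry of a register in this form. The matrix with columns $v\be_1,0,\dots,0$ multiplies by $v$. So these six polynomials can be treated as in \S\ref{case11}, at total cost $O(m)$.

Both requirements on a matrix system hold by construction, and the size and degree are as stated.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{commuting}]
The upper bounds were proved in \S\ref{review}. For large $r$, choose an odd $m$ of order $r/\log r$ such that the system of Proposition \ref{packing} has size at most $r/\kappa$. Then
$$
n=m|A|\ge r^2\,2^{-O(\sqrt{\log r})} .
$$
By Lemma \ref{mmorder} and Proposition \ref{transfer}(2), there is a tuple $X$ with $d(\cC_r,X)\ge2^{2^n}/10$. This proves Theorem \ref{commuting}.

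Regard a tensor in $K^r\ot K^r\ot K^r$ as a tuple of matrices $(X_0,\dots,X_{r-1})$. Put
$$
\iota(X)=(\mathrm{Id},X),\qquad\pi(X_0,\dots,X_{r-1})=(X_0^{-1}X_1,\dots,X_0^{-1}X_{r-1}),
$$
where $\pi$ is defined when $X_0$ is invertible. Clearly $\iota(\cC_r)\subset\s_r(r,r,r)$. A tensor of rank at most $r$ has the form $X_i=gD_ih$ with $D_i$ diagonal. If $X_0$ is invertible, then $\pi$ sends it to the diagonalizable tuple $(h^{-1}D_0^{-1}D_ih)_i$. So Lemma \ref{retract} applies, and
$$
d(\s_r(r,r,r),\iota(X))\ge2^{2^n}/10 .
$$
The tensor $\iota(X)$ has an invertible slice. Its slices are linearly independent, since the members of $X$ are independent and strictly triangular. Hence it is concise, and its border rank is exactly $r$.
\end{proof}

\begin{remark}
We have not tried to minimize the number $11$ in Theorem \ref{eleven}. We do not know whether $d(\s_r(3,r,r))$ is already doubly exponential, or whether the factor $2^{-\kappa_1\sqrt{\log r}}$ in Theorem \ref{main} can be replaced by a constant.
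\end{remark}

\begin{thebibliography}{HIL}

\bibitem[BO]{BO} D. Bates and L. Oeding, {\it Toward a salmon conjecture}, Exp. Math. 20 (2011), 358--370.

\bibitem[BS]{BS} D. Bayer and M. Stillman, {\it On the complexity of computing syzygies}, J. Symbolic Comput. 6 (1988), 135--147.

\bibitem[Be]{Be} F. Behrend, {\it On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946), 331--332.

\bibitem[DK]{DK} J. Draisma and J. Kuttler, {\it Bounded-rank tensors are defined in bounded degree}, Duke Math. J. 163 (2014), 35--63.

\bibitem[EG]{EG} D. Eisenbud and S. Goto, {\it Linear free resolutions and minimal multiplicity}, J. Algebra 88 (1984), 89--133.

\bibitem[Fr]{Fr} S. Friedland, {\it On tensors of border rank $l$ in $\mathbb C^{m\times n\times l}$}, Linear Algebra Appl. 438 (2013), 713--737.

\bibitem[FG]{FG} S. Friedland and E. Gross, {\it A proof of the set-theoretic version of the salmon conjecture}, J. Algebra 356 (2012), 374--379.

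\bibitem[HIL]{HIL} J. Hauenstein, C. Ikenmeyer and J.M. Landsberg, {\it Equations for lower bounds on border rank}, Exp. Math. 22 (2013), 372--383.

\bibitem[Hoa]{Hoa} L.T. Hoa, {\it Finiteness of Hilbert functions and bounds for Castelnuovo--Mumford regularity of initial ideals}, Trans. Amer. Math. Soc. 360 (2008), 4519--4540.

\bibitem[JJ]{JJ} J. Jagie{\l}{\l}a and J. Jelisiejew, {\it Unrestrictions and concise secant varieties}, arXiv:2604.24879.

\bibitem[LM]{LM} J.M. Landsberg and L. Manivel, {\it On the ideals of secant varieties of Segre varieties}, Found. Comput. Math. 4 (2004), 397--422.

\bibitem[LW]{LW} J.M. Landsberg and J. Weyman, {\it On the ideals and singularities of secant varieties of Segre varieties}, Bull. Lond. Math. Soc. 39 (2007), 685--697.

\bibitem[MM]{MM} E. Mayr and A. Meyer, {\it The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. 46 (1982), 305--329.

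\bibitem[MP]{MP} J. McCullough and I. Peeva, {\it Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. 31 (2018), 473--496.

\bibitem[Mn]{Mn} N. Mn\"ev, {\it The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

\bibitem[Mu]{Mu} D. Mumford, {\it Varieties defined by quadratic equations}, in Questions on Algebraic Varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

\bibitem[Ra]{Ra} C. Raicu, {\it Secant varieties of Segre--Veronese varieties}, Algebra Number Theory 6 (2012), 1817--1868.

\bibitem[RS]{RS} I. Ruzsa and E. Szemer\'edi, {\it Triple systems with no six points carrying three triangles}, Colloq. Math. Soc. J\'anos Bolyai 18 (1978), 939--945.

\bibitem[Va]{Va} R. Vakil, {\it Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

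\end{thebibliography}

\end{document}
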